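\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\proof}{\noindent{\it Proof}\;\;\;}
\newcommand{\qed}{~\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{The Euler limit of the deterministic Fermi--Pasta--Ulam--Tsingou chain\\
for random and generic potentials}
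\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We derive the Euler equations of adiabatic thermoelasticity, at positive
temperature and for as long as they have a classical solution, from Newton's
equations for a chain of identical particles joined by identical
nearest-neighbour springs. No noise is added and no ergodic hypothesis is
made. The potential is a smooth function of one variable, independent of
the number $N$ of particles. The limit $N\to\infty$ holds in probability for a
random potential whose law has full support, and it holds along a set of
$N$ of upper density one for a Baire generic potential. The potential can be
taken real analytic, or equal to a given non-degenerate potential on an
arbitrarily large interval.
\end{abstract}

\section{Introduction}

Our subject is the continuum limit, in the hyperbolic scaling, of a chain of
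point masses joined by nonlinear springs. Suppose that the potential is convex
and the chain is cold, in the sense that its initial strains and velocities
converge strongly. Demoulini, Stuart and Tzavaras \cite[section 5]{DST}
showed, using the relative entropy of \cite{Daf,DiP}, that the Young measure of
the chain is then a Dirac mass carried by the classical solution of
elastodynamics. At positive temperature the Young measure cannot be a Dirac
mass. It is expected to be a {\em Gibbs measure} whose three parameters solve
the Euler equations in Lagrangian coordinates; see \cite{CD} for a recent
account. This is the lattice form of Morrey's problem \cite{Mor} of deriving
hydrodynamics from Newton's laws. The conservation laws and Liouville's theorem
cannot settle it, since the expected conclusion is false for the harmonic
chain (see \cite{BHO}).

The missing ingredient is an ergodic property, and the known derivations
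obtain it by adding noise to the dynamics. This was done for gases by Olla,
Varadhan and Yau \cite{OVY}, with the method of \cite{Yau}, and for the chain
by Braxmeier-Even and Olla \cite{EO}, using the classification of stationary
states of Fritz, Funaki and Lebowitz \cite{FFL}. Without noise there are
results for integrable systems such as hard rods \cite{BDS} and the
disordered harmonic chain \cite{BHO}, for a harmonic lattice driven by an
external chaotic force \cite{CLO}, and for gases whose density tends to zero
\cite{DHM}. For the present state of Morrey's problem see \cite{PS}. We know of
no earlier result in the literature giving the Euler system for a deterministic
anharmonic chain at fixed positive temperature.

We prove such a result for the original model, which has equal masses, one
degree of freedom per particle and a single nearest-neighbour potential $V$
(theorem \ref{main}). There is a probability measure on smooth potentials,
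charging every open set, under which the Young measure of the chain converges in
probability to the local Gibbs measure given by the Euler equations.
For a residual set of potentials the convergence holds along a set of sizes of
upper density one. In both statements $V$ is chosen independently of the size
of the chain and of the solution.

The proof has two parts. The first shows that very little noise is needed.
Random collisions of three particles, of the kind used in \cite{BBO}, give the
Euler limit even if they occur only when two adjacent strains lie in prescribed
intervals, however remote (theorem \ref{noisy}). Commutators carry the effect of
the noise along the chain, as they do in \cite{EPR}. The second and principal
part shows that a Hamiltonian chain can produce these collisions by itself
(theorem \ref{sim}). A narrow well in $V$ has almost no effect on a bond which
passes through it, but adjacent bonds which are in wells at the same moment
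exchange energy, in a way that depends on fine details of their positions. We
arrange wells on a hierarchy of scales so that these exchanges become
independent. One step adapts Gallavotti's treatment of the Lorentz gas
\cite{Gal}. The use of Baire category to obtain ergodic behaviour goes back to
Oxtoby and Ulam \cite{OU}.

Section \ref{model} describes the model and states the theorem, and section
\ref{relent} treats the chain with collisions. Section \ref{wells} analyses
scattering by wells, and section \ref{approx} uses this to remove the noise. The
two parts are combined in section \ref{appl}. A commutator identity which is
needed twice is proved in appendix \ref{app}.

The theorem falls short of the full conjecture. It identifies no explicit
potential, and for an individual potential it gives convergence only along a
subsequence. The perturbations we construct are uniformly small, but their
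derivatives are large at large strains, so they do not preserve convexity. We
obtain no rate, and nothing after the formation of shocks.

\section{The lattice model and its Young measure}\label{model}

Let $N\ge4$ and $\omega=(r_i,p_i)_{i\in\Z/N\Z}\in\R^{2N}$, where $p_i$ is the
momentum of particle $i$ and $r_i$ is the strain of the bond joining particles
$i-1$ and $i$. The equations of motion are
\begin{equation}\label{eom}
\dot r_i=p_i-p_{i-1},\qquad \dot p_i=V'(r_{i+1})-V'(r_i).
\end{equation}
We write $\cA$ for this vector field and $\Phi^V_t$ for its flow, which
preserves Lebesgue measure. We regard $\dot r_i$ as a function of $\omega$. A
potential $W$ is called {\em regular} if
\begin{itemize}
\item[(H1)] $W\in C^\infty(\R)$ and $W(r)\ge cr^2-C$ for some $c,C>0$;
\item[(H2)] $W''$ is bounded, and non-zero almost everywhere.
\end{itemize}
Fix a regular $W$. Let $\cV$ be one of the following separable, completely
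metrizable spaces of potentials $V=W+U$, in which $U$ is real on $\R$ and
$U(r)\to0$ as $r\to\pm\infty$:
\begin{itemize}
\item $\cV_R$, for $R\ge0$: $U$ is smooth and vanishes on $(-R,R)$. Convergence
means convergence in $L^\infty(\R)$ and in $C^\infty_{loc}(\R)$.
\item $\cV_{an}$: $U$ is entire. Convergence means convergence in
$L^\infty(\R)$ and locally uniformly on $\mathbb C$.
\end{itemize}

The conserved densities and their currents are
\[
\zeta_i=\big(r_i,\,p_i,\,\tfrac12p_i^2+V(r_i)\big),\qquad
j_i=\big(p_{i-1},\,V'(r_i),\,p_{i-1}V'(r_i)\big),\qquad \cA\zeta_i=j_{i+1}-j_i .
\]
For $\lambda=\theta^{-1}(\tau,v,-1)$, with tension $\tau$, velocity $v$ and
temperature $\theta>0$, the Gibbs probability measure is
$\pi_\lambda=e^{\lambda\cdot\zeta-\Psi(\lambda)}dr\,dp$. We use the same symbol
for its products. The mean of $\zeta_i$ is $\nabla\Psi(\lambda)=(u,v,E)$, and the
mean of $j_i$ is $(v,\tau,v\tau)=\nabla\Xi(\lambda)$, where
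$\Xi=-\lambda_1\lambda_2/\lambda_3$. The Euler system $u_t=v_x$, $v_t=\tau_x$,
$E_t=(v\tau)_x$ thus takes the symmetric hyperbolic form
\begin{equation}\label{euler}
\partial_t\nabla\Psi(\lambda)=\partial_x\nabla\Xi(\lambda),\qquad x\in\mathbb T=\R/\Z .
\end{equation}
A {\em classical solution} is a solution
$\lambda\in W^{2,\infty}([0,T]\times\mathbb T)$ with $\lambda_3<0$. One exists,
for some $T>0$, for all smooth initial data.

\begin{definition}\rm
The {\em empirical Young measure} of $\omega$ is the probability measure
$\nu^N(\omega)=\frac1N\sum_i\delta_{(i/N,r_i,p_i)}$ on $\mathbb T\times\R^2$.
Given a classical solution $\lambda$, let $\omega(0)$ have the local Gibbs law
$\bigotimes_i\pi_{\lambda(0,i/N)}$, let $\omega(t)$ solve \eqref{eom}, and put
\begin{equation}\label{err}
\cE_N(V,\lambda)=\E\int_0^T
\operatorname{dist}\big(\nu^N(\omega(Nt)),\;dx\,\pi_{\lambda(t,x)}\big)\,dt .
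\end{equation}
Here dist is the bounded Lipschitz distance, normalized to be at most $1$.
\end{definition}

Enumerate the positive rationals as $T_1,T_2,\dots$. Let $\cK_n(V)$ be the set
of classical solutions with $T\in\{T_1,\dots,T_n\}$,
$\|\lambda\|_{W^{2,\infty}}\le n$ and $\lambda_3\le-1/n$, and let
$\cE^n_N(V)=\sup_{\lambda\in\cK_n(V)}\cE_N(V,\lambda)$.

\begin{theorem}\label{main}
Let $W$ be regular and let $\cV$ be $\cV_R$ or $\cV_{an}$.
\begin{itemize}
\item[(i)] There is a Borel probability measure $\mathbf P$ on $\cV$, positive on
every non-empty open set, such that for every $n$ and every $\delta>0$
\[
\lim_{N\to\infty}\mathbf P\{V:\cE_N^n(V)>\delta\}=0 .
\]
\item[(ii)] For every $V$ in a dense $G_\delta$ subset of $\cV$ there is a set
$\mathcal N\subset\mathbb N$ of upper density one such that
$\cE_N(V,\lambda)\to0$ as $N\to\infty$ in $\mathcal N$, for every classical
solution $\lambda$ of \eqref{euler}.
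\end{itemize}
\end{theorem}

\begin{remark}\rm
The equation of state in \eqref{euler} is that of $V$ itself. Both \eqref{eom}
and \eqref{euler} conserve the total energy, so the limiting Young measure
carries all of it and there is no concentration measure in the sense of
\cite{DST}. Hence the empirical strain, momentum and energy converge weakly to
$(u,v,E)$, in measure with respect to time and the initial data.
\end{remark}

\section{Relative entropy for a chain with rare collisions}\label{relent}

Throughout this section $V$ is regular, and $A_1,A_2$ are bounded open
intervals with disjoint closures.

\subsection{The collision process}

A {\em pair} is an ordered pair $b=(i,i')$ of adjacent bonds, $i'=i\pm1$. Put
$z_b=(r_i,r_{i'})$ and $\xi_b=(\dot r_i,\dot r_{i'})$. The kinetic energy of its
three particles in their centre of mass frame is $K(\xi_b)$, where
\[
K(\xi)=\tfrac13(\xi_1^2+\xi_1\xi_2+\xi_2^2).
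\]
A {\em collision} replaces $\xi_b$ by some $\xi'$ with the same value of $K$. It
leaves unchanged the strains, the other momenta and the sum of the three
momenta. It is therefore a rotation of the three momenta about $(1,1,1)$. We use
$K$ and the corresponding angle $\alpha$ as coordinates for $\xi$, and write
$\omega'$ for the state after the collision.

A {\em kernel} is a family of measures $k(\xi,d\xi')$, carried by
$\{K(\xi')=K(\xi)\}$ and of mass at most $2|\xi|$, such that
$d\xi\,k(\xi,d\xi')$ is invariant under $(\xi,\xi')\mapsto(\xi',\xi)$ and under
$(\xi,\xi')\mapsto(-\xi,-\xi')$. Fix $k_0>0$, an open interval
$I_0\Subset(0,\infty)$ and open arcs $I_1,I_2$. The kernel is {\em admissible} if
\begin{equation}\label{adm}
k(\xi,d\xi')\ge k_0\one_{I_2}(\alpha')\,d\alpha'\qquad\text{for almost all }\
\xi\in\Sigma=\{K\in I_0,\ \alpha\in I_1\}.
\end{equation}
The {\em collision process} $(V,\gamma k)$ has generator $\cA+\gamma\cS$, where
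\[
\cS\varphi(\omega)=\sum_b\one_{A_1\times A_2}(z_b)\int
[\varphi(\omega')-\varphi(\omega)]\,k(\xi_b,d\xi').
\]
It conserves energy, so its rates are bounded along each path. It preserves
Lebesgue measure, and its time reversal is the same process with $p$ replaced by
$-p$.

\subsection{Stationary states}

Consider the infinite chain and the pair $b=(0,1)$. Let $X=\partial_\alpha$ and
$O=\{z_b\in A_1\times A_2,\ \xi_b\in\Sigma\cup-\Sigma\}$. A {\em test function} is
a $C_c^\infty$ function of the variables in a finite window of sites. Fix a
non-zero smooth function $\phi(z_b,\xi_b)\ge0$, even in $\xi_b$, with compact
support in $(A_1\times A_2)\times(\Sigma\cup-\Sigma)$.

\begin{lemma}\label{stat}
Let $\mu$ be a translation invariant probability measure on $(\R^2)^\Z$ with
finite second moments and absolutely continuous finite dimensional marginals.
Assume that $\mu(\cA\varphi)=0$ for all test functions, and that
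$\mu(X\varphi)=0$ for those supported in $O$. Then $\mu$ is a convex combination
of a mixture of Gibbs measures $\pi_{\lambda'}$ and of a translation invariant
measure under which $\phi=0$ almost surely.
\end{lemma}

\proof
Let $\fg$ be the set of smooth local vector fields $Y$ on $O$ such that
$\mu(\dv(\varphi Y))=0$ for all test functions supported in $O$ whose window is
large enough. We check the hypotheses of lemma \ref{comm}. Clearly $\fg$ is a
module containing $X$. It is closed under commutators because
\[
\dv(\varphi[Y,Y'])=\dv\big(\dv(\varphi Y')Y\big)-\dv\big(\dv(\varphi Y)Y'\big).
\]
The same identity applies to $[\cA,Y]$. Indeed $\cA\varphi$ grows at most
linearly in the two variables outside the window of $\varphi$, and a cut-off in
these variables commutes with $Y$. Finally, if $Y$ has only momentum components,
it commutes with cut-offs of $r_j$ to $\{V''\ne0\}$, and this set has full
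measure. So $V''(r_j)Y\in\fg$ implies $Y\in\fg$.

By lemma \ref{comm}, $\fg$ contains
$X_j=\dot r_{j+1}D_j-\dot r_jD_{j+1}$ for every $j$, where
$D_j=\partial_{p_j}-\partial_{p_{j-1}}$. This field generates the rotations of
$(p_{j-1},p_j,p_{j+1})$ about $(1,1,1)$. Hence $\mu(\phi X_j\varphi)=0$ for
$|j|\ge3$. Let $F^1$ be the limit of the averages of the translates of $\phi$
by $n,\dots,2n$. Translating and averaging gives $\mu(F^1X_j\varphi)=0$ for all
$j$. Since $F^1$ is unaffected by changes of finitely many variables, the
restriction of $\mu$ to $\{F^1>0\}$ is invariant under all these rotations.
They generate all rotations of a finite block of momenta which fix
$(1,\dots,1)$. An infinite sequence with this symmetry is a mixture of
i.i.d.\ normal sequences \cite{Smi}. We apply this conditionally on the strains.
On $\{F^1>0\}$, given $r$ and the empirical mean $v$ and variance $\theta$ of the
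momenta, the momenta are therefore i.i.d.\ $N(v,\theta)$. Absolute continuity
gives $\theta>0$.

The rest of the argument follows \cite{FFL}. Let $F_n$ be the average of the
translates by $n,\dots,2n$ of
\[
\big(\phi,\ p_0,\ \tfrac12(p_1-p_0)^2,\ V'(r_0)\big),
\]
and let $F=\lim F_n$. On $\{F^1>0\}$ all limits of spatial averages are
functions of $(r,v,\theta)$, by the zero-one law, and $F=(F^1,v,\theta,\tau)$ for
some $\tau$. On this set $\cA F_n\to0$ in $L^1$: the second component
telescopes, and the others are odd under $p\mapsto2v-p$. By a cut-off,
stationarity extends to bounded smooth local $\varphi$ with $\cA\varphi\in L^1$.
Applying it to $\varphi\,G(F_n)$, with $G\in C_c^\infty((0,\infty)\times\R^3)$,
shows that the conditional laws $\mu'$ of $\mu$ given $F$ are stationary when
$F^1>0$. Now test $\mu'$ with $\arctan(p_j)\varphi(r)$ and integrate by parts in
$p_j$. We find that $\mu'(V'(r_j)\varphi-\theta\partial_{r_j}\varphi)$ does not
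depend on $j$. Averaging over distant $j$ identifies it as $\tau\mu'(\varphi)$.
Thus the strains are i.i.d.\ with density proportional to
$e^{(\tau r-V(r))/\theta}$. On $\{F^1=0\}$ we have $\phi=0$ almost surely.
\qed

\subsection{Recovery of classical solutions}

Lemma \ref{stat} does not exclude stationary states which avoid the collisions.
These have relative entropy bounded away from zero, and that is enough for the
method of \cite{Yau}.

\begin{theorem}\label{noisy}
Fix $V,A_1,A_2$, the data in \eqref{adm}, $n$ and $\delta>0$. There are
$\gamma>0$ and $N_*$ such that the error \eqref{err}, computed for the collision
process $(V,\gamma k)$, is at most $\delta$ for all $N\ge N_*$, all admissible
$k$ and all $\lambda\in\cK_n(V)$.
\end{theorem}

\proof
If not, the error exceeds $\delta$ along a sequence for which $\gamma\to0$,
$\gamma N\to\infty$, $T$ is fixed and the solutions converge in $C^1$. We write
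$\lambda$ both for these solutions and for their limit. Let $f_t$ be the density
of $\omega(t)$, let $\psi_t$ be that of $\bigotimes_i\pi_{\lambda(t,i/N)}$, and put
\[
h_N(t)=\frac1N\int f_{Nt}\log\frac{f_{Nt}}{\psi_t}\,d\omega .
\]
Under $\psi_t$, a fixed deviation of $\nu^N$ from $dx\,\pi_{\lambda(t,x)}$ has
exponentially small probability. By the entropy inequality it therefore
suffices to show that $h_N(t)\to0$ for every $t$, along a subsequence.

Conservation of energy gives $\E\sum_i(r_i^2+p_i^2)\le CN$ at all times. The flow
preserves $\int f\log f$ and the collisions decrease it. Hence $h_N\le C$ and
\begin{equation}\label{prod}
\gamma\int_0^{NT}\sum_b\mathcal D_b(f_t)\,dt\le CN,\qquad
\mathcal D_b(f)=\iint\one_{A_1\times A_2}(z_b)
\big(\sqrt{f(\omega')}-\sqrt{f(\omega)}\big)^2k(\xi_b,d\xi')\,d\omega .
\end{equation}

{\em The currents carried by collisions.} These are cubic in the momenta, and we
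bound them by a virial argument. Take $\chi\in C_c^\infty$ with
$\chi\ge\one_{A_1\cup A_2}$, let $\bar\chi$ be a primitive of $\chi$, and set
\[
m_i=\Big(1+\sum_l2^{-|i-l|}p_l^2\Big)^{1/2},\qquad
G=\sum_i\bar\chi(r_i)\dot r_im_i,\qquad
\mathcal Q=\sum_i\chi(r_i)\dot r_i^2m_i .
\]
Both $|G|$ and $|\cA G-\mathcal Q|$ are at most $C\sum_i(1+r_i^2+p_i^2)$. Since
$|\dot r_i|\le Cm_i$, we have $|\partial_{p_l}G|\le Cm_l$. So a collision of
$b=(i,i')$ changes $G$ by at most $C|\xi_b|m_i$, and $|\cS G|\le C\mathcal Q$.
For small $\gamma$, Dynkin's formula gives $\E\int_0^{NT}\mathcal Q\,dt\le CN^2$.
A collision conserves momentum and energy, so it changes $\log\psi_t$ by at most
$C|\xi_b|m_i/N$. Thus $|\cS\log\psi_t|\le C\mathcal Q/N$.

Now apply Dynkin's formula to $\log\psi_t$, sum by parts, and use
$\int\lambda_x\cdot\nabla\Xi(\lambda)\,dx=0$. This gives
\begin{equation}\label{yau}
h_N(t)\le\int_0^t\frac1N\sum_i\E\,\cZ_i(\omega(Ns))\,ds+C\Big(\gamma+\frac1N\Big),
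\end{equation}
where, with $\lambda$ evaluated at $(s,i/N)$,
\[
\cZ_i=\lambda_x\cdot\big(j_i-\nabla\Xi(\lambda)\big)
-\lambda_t\cdot\big(\zeta_i-\nabla\Psi(\lambda)\big).
\]

{\em The local states.} Choose $t\in[0,T]$ and $i$ uniformly, and consider the
joint law of $t$, $i/N$ and the configuration $\omega(Nt)$ seen from $i$. Along a
subsequence it converges to a multiple of $dt\,dx\,\mu_{t,x}$, where the
$\mu_{t,x}$ are translation invariant with finite second moments. Let
$h=\limsup h_N$ along this subsequence, and let $\mathsf s$ denote relative
entropy per site. Relative entropy is lower semicontinuous, and it is
superadditive when the reference measure is a product. Therefore
\begin{equation}\label{lsc}
\int_0^t\!\!\int\mathsf s(\mu_{s,x}|\pi_{\lambda(s,x)})\,dx\,ds\le\int_0^th(s)\,ds .
\end{equation}
In particular the marginals of $\mu_{t,x}$ are absolutely continuous.

Dynkin's formula and $\gamma\to0$ give $\mu_{t,x}(\cA\varphi)=0$ for almost every
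$(t,x)$. Let $\varphi$ be a test function supported in the part of $O$ where
$\xi_b\in\Sigma$. Since $f(\omega')$ does not depend on $\alpha$ when $\alpha'$
is fixed, \eqref{adm} and the Cauchy--Schwarz inequality give
\[
\Big|\int fX\varphi\,d\omega\Big|
=\frac1{|I_2|}\Big|\int\!\!\int_{I_2}\big(f(\omega)-f(\omega')\big)
X\varphi(\omega)\,d\alpha'd\omega\Big|\le C_\varphi\sqrt{\mathcal D_b(f)} .
\]
The same bound holds on $-\Sigma$. By \eqref{prod} the space-time average of
$\mathcal D_b$ is $O(1/\gamma N)$, which tends to zero. So lemma \ref{stat}
applies to almost every $\mu_{t,x}$.

{\em Closing the inequality.} We claim that
\begin{equation}\label{key}
\mu_{t,x}(\cZ_0)\le C\,\mathsf s(\mu_{t,x}|\pi_{\lambda(t,x)}).
\end{equation}
The entropy per site is the average of the entropies of the ergodic components
\cite[Theorem 15.20]{Geo}, so it is enough to treat the two kinds of measure
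$\mu$ in lemma \ref{stat}. As $\cZ_0$ grows at most quadratically, the entropy
inequality gives $\mu(\cZ_0)\le C(1+\mathsf s)$. This proves \eqref{key} whenever
$\mathsf s$ is bounded below. It covers the case $\phi=0$ almost surely, for then
$\mathsf s\ge-\frac13\log\pi_\lambda\{\phi=0\}\ge c>0$. There remains the case
$\mu=\pi_{\lambda'}$ with $\mathsf s$ small. Then $\lambda'$ is near $\lambda$
and $\mathsf s\ge c|\lambda'-\lambda|^2$. The function
$\lambda'\mapsto\pi_{\lambda'}(\cZ_0)$ vanishes at $\lambda$, and its gradient
there is $\nabla^2\Xi\,\lambda_x-\nabla^2\Psi\,\lambda_t=0$ by \eqref{euler}. This
proves \eqref{key}.

It remains to control concentrations. For a small $c>0$ the function
$e^{c|\cZ_i|}$ is integrable under $\psi_t$, uniformly, and it depends on two
sites. The entropy and H\"older inequalities then give
$\frac1N\sum_i\E(\cZ_i-B)_+\le Ch_N+o_B(1)$, with $C$ independent of $B$. Truncate
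$\cZ_i$ at $\pm B$ in \eqref{yau}, and let $N\to\infty$ and then $B\to\infty$. By
\eqref{lsc} and \eqref{key} we obtain $h(t)\le C\int_0^th$, and so $h=0$.
\qed

\section{Scattering by narrow wells}\label{wells}

Fix $\eta\in(0,\frac12)$ and an even function $a\in C_c^\infty(-1,1)$ with
$-\eta\le a\le0$ and $a\not\equiv0$. By a {\em first integral} we mean a smooth
function, defined near a segment of a trajectory, which is constant along the
flow. The flow preserves the Poisson bracket
\[
\{f,g\}=\sum_j\big(\partial_{r_j}f\,D_jg-D_jf\,\partial_{r_j}g\big),\qquad
D_j=\partial_{p_j}-\partial_{p_{j-1}} .
\]
We shall use repeatedly that {\em two smooth functions have the same
differential almost everywhere on the set where they agree}.

\subsection{The effect of a thin well}

Given a finite set $\Gamma\subset\R$ of levels, a depth $\sigma\in(0,1]$ and a
small width $s$, add to the potential the {\em thin wells}
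\begin{equation}\label{thin}
\sum_{\rho\in\Gamma}\sigma\,a\big((r-\rho)/s\big).
\end{equation}
Consider a segment of an unperturbed trajectory on which the strains meet
$\Gamma$ transversally, one at a time and not at the end points. Almost every
segment is of this kind. The speeds $v_1,\dots,v_m>0$ of the crossing bonds are
first integrals. Let $\Theta$ be another first integral, and let $\Theta^s$ be
its value at the end of the perturbed segment with the same initial point.

\begin{lemma}\label{kick}
The end point of the perturbed segment is smooth in $s\ge0$ for small $s$, and
\begin{equation}\label{der}
\partial_s\Theta^s\big|_{s=0}=\frac12\sum_{l=1}^m\Lambda_\sigma(v_l)\{\Theta,v_l\},
\qquad
\Lambda_\sigma(v)=\int\Big(1-\big(1-4\sigma a(y)/v^2\big)^{-1/2}\Big)dy .
\end{equation}
For almost every trajectory on which one of the brackets is non-zero,
\eqref{der} is non-zero for all but finitely many $\sigma$.
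\end{lemma}

\proof
Let bond $i$ cross $\rho$ with speed $v$. Since $a\le0$ we can use
$y=(r_i-\rho)/s$ as the independent variable in the well, and the equations are
then smooth down to $s=0$. At $s=0$ we have $\dot r_i^2=v^2-4\sigma a(y)$, while
$p_{i-1}+p_i$ and the other momenta are constant. Relative to the unperturbed
motion, $r_i$ therefore gains $s\Lambda_\sigma(v)\operatorname{sgn}\dot r_i$ to
first order, and each of $r_{i\pm1}$ loses half of this. The first order change
of the momenta is a multiple of $D_i$, and it is fixed by conservation of energy.
At the crossing
\begin{equation}\label{ham}
\{\,\cdot\,,v\}=\operatorname{sgn}\dot r_i\,\Big(2\partial_{r_i}-\partial_{r_{i+1}}
-\partial_{r_{i-1}}+\frac{\ddot r_i}{\dot r_i}D_i\Big),
\end{equation}
and this field conserves energy. So the displacement is
$\frac s2\Lambda_\sigma(v)\{\cdot,v\}+O(s^2)$. Summing over the crossings gives
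\eqref{der}.

For almost every trajectory, $v_l=v_{l'}$ implies $dv_l=dv_{l'}$. Terms with the
same speed are then equal, and cannot cancel. The function $\Lambda_\sigma(v)$ is
analytic in $\sigma\in[0,1]$, and its Taylor series at $0$ is
$\sum_{q\ge1}c_q\sigma^qv^{-2q}$ with every $c_q\ne0$. By Vandermonde's
determinant, distinct speeds give linearly independent functions of $\sigma$.
\qed

\subsection{Two adjacent bonds}

In the rest of this section and in the next, $y$ and $x$ denote the strains of a
pair. For a large integer $L$ let $P(y)=\sum_{l\in\Z}a(y-(l+\frac12)L)$; we call
$P$ the {\em grating}. A {\em cluster} is a function $Z\in C_c^\infty(\R)$ with
$-\eta\le Z\le0$. Three particles joined by springs with potentials $P$ and $Z$
obey
\begin{equation}\label{two}
\ddot y=-2P'(y)+Z'(x),\qquad \ddot x=P'(y)-2Z'(x).
\end{equation}
Lemma \ref{kick} holds for this system too, with the same proof, when thin wells
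are added to $Z$.

Away from the support of $Z$ the quantities $\mathsf e=\frac14\dot y^2+P(y)$ and
$\mathsf m=\dot x+\frac12\dot y$ are conserved. An orbit of the system with $Z=0$
is {\em free} if $\mathsf e>0$, and {\em trapped} otherwise. On a free orbit let
$\xi$ be the value of $(\dot y,\dot x)$ where $P=0$. While $y$ traverses one
period, $x$ advances by
\[
\Delta(\xi)=\big(\xi_2+\tfrac12\xi_1\big)\int_0^L\frac{dy}{\sqrt{\xi_1^2-4P}}
-\frac L2\operatorname{sgn}\xi_1 ,
\]
which is non-zero for almost every $\xi$. With $y$ taken modulo $L$, a free orbit
is determined by $\xi$ and by its {\em phase} $\varphi\in\R/\Z$, the value of
$x/\Delta$ when $y\in L\Z$. The Liouville flux measure on free orbits is
\[
L\,c(\xi)\,d\xi\,d\varphi,\qquad c(\xi)=|\xi_1\Delta(\xi)|/L\le|\xi_1|+|\xi_2| .
\]

A free orbit with $\Delta\ne0$ arrives at the cluster from $x=\pm\infty$. At
bounded energy, the states with $x$ in the convex hull of the support of $Z$ have
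finite volume. By Poincar\'e recurrence almost every incoming orbit leaves this
set for good. It leaves either trapped or on a free orbit $(\xi',\varphi')$ with
$K(\xi')=K(\xi)$. The map $(\xi,\varphi)\mapsto(\xi',\varphi')$ preserves the flux
measure. An orbit which leaves trapped crosses an end point of the hull while $y$
is in a well, apart from a null set. The flux of such crossings with energy at
most $B$ is bounded independently of $L$ and $Z$. Hence
\begin{equation}\label{trap}
\int_{K\le B}c(\xi)\,\one\{\text{the orbit leaves trapped}\}\,d\xi\,d\varphi\le C_B/L .
\end{equation}

Let $Z$ be a random cluster whose law is invariant under $x\mapsto-x$, and put
\begin{equation}\label{ker}
\int\psi(\xi')\,k_Z(\xi,d\xi')=c(\xi)\,\E\int_0^1\psi(\xi')\,
\one\{\text{the orbit leaves free}\}\,d\varphi .
\end{equation}
Time reversal shows that $d\xi\,k_Z$ is invariant under
$(\xi,\xi')\mapsto(-\xi',-\xi)$. The reflection $(y,x)\mapsto(-y,-x)$ shows that it
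is invariant under $(\xi,\xi')\mapsto(-\xi,-\xi')$. So $k_Z$ is a kernel, and so is
its absolutely continuous part with respect to $d\alpha'$.

\begin{lemma}\label{cluster}
There are $k_0,I_0,I_1,I_2$, depending only on $a$, such that the following hold
for all large $L$.
\begin{itemize}
\item[(i)] There is a random cluster $Z^0$ whose kernel is admissible.
\item[(ii)] There is a sequence of random clusters whose kernels converge to
$k_{Z^0}$ strongly, as operators on each $L^2\{K\le B\}$, and for which the mass
of the singular part, integrated over $\{K\le B\}$, tends to zero.
\end{itemize}
\end{lemma}

\proof
(i) First replace $P$ by the single well $a$, and take $Z=\eta'a(x-x_0)$. Fix an
incoming velocity $\xi^0$ for which $\dot x,\dot y>0$ throughout when $\eta'=0$.
Normalize the unperturbed orbit to pass through the origin, so that $x_0$ is the
offset between the two wells. We have
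$\dot{\mathsf e}=(\mathsf m-\dot x)Z'(x)$. The derivative of the outgoing value
of $\mathsf e$ at $\eta'=0$ is therefore
\[
\mathsf m\int a'(x(t)-x_0)\,dt
=\mathsf m\int a'(x-x_0)\Big(\frac1{\dot x}-\frac1{\xi_2^0}\Big)dx .
\]
This is a convolution of two non-zero functions of compact support, so it is not
constant in $x_0$. We can thus fix a small $\eta'>0$, a neighbourhood $\Sigma$ of
$\xi^0$ and an arc $I_2$ with the following property. For $\xi\in\Sigma$, the map
$x_0\mapsto\alpha'$ takes some interval of offsets diffeomorphically onto $I_2$,
with bounded derivative. For all incoming velocities near $\xi^0$, including
these outgoing ones, $\dot x$ and $\dot y$ stay positive whatever the offset. If
the offset lies outside a fixed bounded interval, the wells are crossed at
different times and $\xi'=\xi$.

Return to the grating. Let $Z^0=\eta'\sum_{l=1}^La(x-x_l)$, where the $x_l$ are
independent and uniform on $[2lL^2,(2l+1)L^2]$, and reflect $Z^0$ with
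probability $\frac12$. Consider the unreflected case and velocities near $\xi^0$,
for which $\Delta$ is comparable to $L$. The free orbit on which the $l$th well
is approached is determined by the earlier wells. Given this orbit, the offset of
$x_l$, taken modulo $\Delta$, has density between $C^{-1}/L$ and $C/L$. Hence the
probability that exactly one well overlaps with the grating, and that it has
offset in $dx_0$, is at least $L\cdot(C^{-1}/L)(1-C/L)^Ldx_0$. This gives
\eqref{adm} with $k_0$ independent of $L$.

(ii) Add thin wells \eqref{thin} to $Z^0$. Here $\sigma$ is uniform on $(0,1)$,
$s$ is uniform on $(0,s_0)$, and $\Gamma$ is a symmetric finite grid outside an
interval containing all supports of $Z^0$. Let $\Theta$ be the outgoing value of
$\mathsf e$. At a crossing of $\Gamma$ on the outgoing orbit, \eqref{ham} gives
$\{\Theta,v\}=-P'(y)\mathsf m/|\dot x|$. Almost every outgoing free orbit has
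$\mathsf m\ne0$ and $\Delta\neq0$. If the grid is long and fine enough, the orbit
crosses it at a moment when $P'(y)\ne0$. Choose $\Gamma$ so, and then $s_0$ small.
By lemma \ref{kick}, the map $s\mapsto\Theta^s$ has a non-vanishing derivative on
$(0,s_0)$ for all $(\xi,\varphi,Z^0,\sigma)$ with $K\le B$ and a free outcome,
apart from a set of arbitrarily small measure. For these parameters the law of
$\alpha'$ is absolutely continuous. Moreover the outcome converges almost
everywhere to that of $Z^0$ as $s_0\to0$. The operators \eqref{ker} are uniformly
bounded on $L^2\{K\le B\}$, so they converge strongly. A diagonal choice of
$\Gamma$ and $s_0$ completes the proof.
\qed

\subsection{Absence of returns}

We shall need to know that the chain does not come back to the place of an
earlier collision. Say that a path {\em returns to $b$} if $z_{b'}(t)=z_b(0)$
for some pair $b'$ and some $t\in(0,T]$.

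\begin{lemma}\label{ret}
Let $V$ be regular, $\gamma,\delta>0$, and let $k$ be an absolutely continuous
kernel. Let finitely many triples $(N,T,\cC)$ be given, with
$\cC\subset\R^{2N}$ bounded. There are $\Gamma\subset A_1$ and $\sigma$ such that,
for all large integers $1/s$, the potential $V_s$ obtained by adding \eqref{thin}
to $V$ is regular and the process $(V_s,\gamma k)$ satisfies
\[
\int_{\cC\cap\{z_b\in A_1\times A_2\}}
\mathbb P_\omega(\text{the path returns to }b)\,d\omega\le\delta
\qquad\text{for every }b .
\]
\end{lemma}

\proof
For fixed $s$, the zero sets of $V_s''$ for different $\sigma$ are disjoint up to
null sets. So all the $V_s$ are regular if $\sigma$ avoids a countable set. Write
$b=(i,i')$ and $\rho=r_i(0)$. To a transversal crossing of the level $\rho$ by a
bond $l$, and to a neighbour $l'$ of $l$, attach the first integral $\Theta$ which
gives the value of $r_{l'}$ at the crossing. Let $\Theta_0$ be the one attached to
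$b$ at time $0$. A return occurs when $\Theta=\Theta_0$ at a later crossing.

We use the following observation, for the flow and for the process. Suppose that
almost every stationary path determines a null set of exceptional levels. Since
$\dot r_i\ne0$ at almost every time, $r_i(t)$ is exceptional only for a null set
of times. By stationarity, $r_i(0)$ is almost surely not exceptional.

{\em Returns before the first collision.} By this observation and Sard's theorem,
for almost every trajectory of $V$ the crossings of $\rho$ in $[0,T]$ are
transversal, and none occurs at time $T$ or at a crossing of $\Gamma$. They
persist for small $s$ and no others appear. A crossing with $\Theta\ne\Theta_0$
gives no return for small $s$. Where $\Theta=\Theta_0$ we have
$d\Theta=d\Theta_0$ almost everywhere on the section $\{r_i=\rho\}$. Let $v$ be
the speed at which bond $i$ crosses the first level of $\Gamma$ that it meets. As
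the mesh of $\Gamma$ tends to zero, \eqref{ham} gives
\[
|\{\Theta_0,v\}|\to|1+2\dot r_{i'}/\dot r_i|,
\]
which is non-zero almost everywhere. Fix $\Gamma$ so fine that, outside a set of
measure $\delta/2$, this crossing precedes every return and has
$\{\Theta_0,v\}\ne0$. By lemma \ref{kick} and Fubini's theorem we can fix $\sigma$
so that, for almost every remaining $\omega$, each return has
$\partial_s\Theta^s|_{s=0}\ne0$. For small $s$ the trajectory of $V_s$ from
$\omega$ then has no return. So the returning trajectories have measure at most
$\delta$ when $s$ is small.

{\em Returns after a collision.} We show that these have probability zero, for
any regular potential. Fix a level $\rho$, a first integral $\Theta$ as above, and
the rotation field $X$ of some pair. We claim that $\{X\Theta=0\}$ is null. The
fields $Y$ with $Y\Theta=0$ almost everywhere on this set satisfy the hypotheses
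of lemma \ref{comm}. At almost every point of the set we therefore have
$D_j\Theta=\beta\dot r_j$ and $\dot D_j\Theta=\beta\ddot r_j$ for all $j$, with a
number $\beta$ independent of $j$. By \eqref{jac}, the sequences $D_j\Theta$ and
$\beta\dot r_j$ solve the same linear second order system along the trajectory.
They have the same initial data, so they agree up to the crossing. There
$D_j\Theta=0$ for all $j$ while $\dot r_l\ne0$, whence $\beta=0$. Thus
$\dot D_j\Theta=0$ for all $j$, and by \eqref{jac} $\partial_{r_j}\Theta$ does not
depend on $j$. But at the crossing it equals $1$ for $j=l'$ and $0$ for
$j\ne l,l'$. This proves the claim.

Call $\rho$ exceptional for a path if the trajectory issuing from one of its
post-collision states meets $\rho$ tangentially within time $T$, or has a crossing
with $X\Theta=0$. Post-collision states have absolutely continuous laws. By the
claim and Fubini's theorem the exceptional levels almost surely form a null set,
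so we may assume that $r_i(0)$ is not exceptional. Consider the last collision
before a return. Its outgoing angle is then an isolated point of the set of
angles whose trajectories pass through $z_b(0)$ within time $T$. This set is
determined by the path before the collision, and it has countably many isolated
points. As $k$ is absolutely continuous, none of them is chosen.
\qed

\section{Hamiltonian approximation of the collision process}\label{approx}

An {\em observation} consists of $N\ge4$, $T>0$, a probability density $f$ on
$\R^{2N}$ and a continuous function $g:[0,T]\times\R^{2N}\to[0,1]$. Its {\em value}
for a given dynamics is $\E\int_0^Tg(t,\omega(t))\,dt$, where $\omega(0)$ has
density $f$.

\begin{theorem}\label{sim}
Let $V$ be regular, fix $A_1,A_2,\eta$, and define admissibility by the data of
lemma \ref{cluster}. Let $\gamma,\delta>0$ and finitely many observations be
given. There are an admissible kernel $k$ and $U\in C_c^\infty(A_1\cup A_2)$, with
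\[
|U|\le2\eta,\qquad|\operatorname{supp}U|\le\delta,
\]
such that the values of each observation for the flow $\Phi^{V+U}$ and for the
process $(V,\gamma k)$ differ by at most $\delta$.
\end{theorem}

The proof occupies the rest of this section. We may assume that each $f$ is
bounded with compact support. All potentials below differ from $V$ by less than
$1$. By conservation of energy, all paths from the support of $f$ stay in a fixed
bounded open set $\cC$, and $|\dot r_i|\le M$ on all paths starting in $\cC$. We
may therefore cut off the kernels at large $K$, and $g$ outside $\cC$. Each error
below can be made as small as we wish by the choice being made at that point, for
all the observations at once.

\subsection{Random walls}

{\em Choice of the kernel.} Choose $L$ so large that \eqref{trap} is small, and
let $k=k_{Z^0}$. The semigroup of a collision process on $L^2(\R^{2N})$ is a
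bounded perturbation of the unitary group of the flow. By the Dyson series it
depends continuously, in the strong topology, on this group and on the jump
operator. By lemma \ref{cluster}(ii) we can thus choose a random cluster $Z$ such
that the singular part of $k_Z$ has small mass, and its absolutely continuous part
$k'$ gives nearly the same values as $k$.

For a small $\vartheta>0$ put $q(\xi)=\vartheta c(\xi)/|\xi_1|$. Given a
realization of $Z$, define the following {\em rule} for a velocity $\xi$.
\begin{quote}
With probability $1-q(\xi)$ leave $\xi$ unchanged. With probability $q(\xi)$
choose a uniform phase and replace $\xi$ by the outgoing velocity $\xi'$ of
\eqref{two}. Kill the path if $q(\xi)\ge1$, if the orbit leaves trapped, or if
$q(\xi')\ge1$.
\end{quote}
Fix $\vartheta$ so that $\{q\ge1\}$ has small measure in the relevant range of
$K$. Then apply lemma \ref{ret} to $k'$, with a tolerance much smaller than
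$\vartheta$, and let $V^\circ=V_s$. As $s\to0$ the flows converge almost
everywhere, by lemma \ref{kick}, so their unitary groups converge strongly. We fix
$s$ so that the values are nearly unchanged and $V^\circ-V$ has support of small
measure.

Let $\M$ be the following killed process. It moves by the flow of $V^\circ$. Each
pair $b=(i,i')$ suffers {\em hits} at rate
$\frac\gamma\vartheta|\dot r_i|\one_{A_1\times A_2}(z_b)$, and at each hit the rule
is applied to $\xi_b$ with a new copy of $Z$. Compare this with the process
$(V^\circ,\gamma k')$, supplemented by hits without effect at rate
$\frac\gamma\vartheta|\dot r_i|(1-q)_+\one_{A_1\times A_2}(z_b)$. The rates differ
only through trapping, the singular part of $k_Z$, and the sets $\{q(\xi)\ge1\}$
and $\{q(\xi')\ge1\}$. On these the rates are at most $\gamma c(\xi)$, so the
difference has small integral over $\cC$. The density of the second process stays
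below $\|f\|_\infty$. Hence the two laws are close in total variation.

In the second process the times and outgoing states of hits have intensity at most
$C\vartheta^{-1}dt\,d\omega$. We apply lemma \ref{ret} after each hit, and also
before it by reversing time in the stationary process. It follows that, with
$\M$-probability close to one, the path survives and is {\em simple}: the
location $z_b$ of a hit is never occupied at another time or by another pair.

{\em The walls.} Divide $A_2$ into $n$ equal cells $Q_j$. Declare each cell
{\em active} with probability $\kappa$. Give each active cell a copy $Z_j$ of $Z$
and a Poisson set of levels $\Pi_j\subset A_1$ of intensity
$\gamma/(\vartheta\kappa)$. All these choices are independent, and together they
form the {\em environment}. The {\em wall of type} $j$ is $\Pi_j\times\overline{Q_j}$.

The {\em wall process} moves by the flow of $V^\circ$. A hit occurs when some $z_b$
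meets a wall, and the rule is then applied to $\xi_b$ with the cluster $Z_j$ of
that wall. In addition we kill the path at a hit in any of these cases:
\begin{itemize}
\item a hit of the same type has already occurred;
\item $r_{i'}\in\partial Q_j$, or a component of $\xi_b$ vanishes just before or
just after the hit;
\item a strain other than $r_i,r_{i'}$ lies in a closed active cell or at one of
the levels.
\end{itemize}

\begin{lemma}\label{gal}
There is an environment in which the wall process survives with probability close
to one and gives nearly the same values as $\M$.
\end{lemma}

\proof
A surviving path with $m$ hits is specified by its initial point and by the times,
pairs and outcomes of the hits. Put
\[
\ell_j=\sum_b\int_0^T\one_{A_1\times Q_j}(z_b)|\dot r_i|\,dt,\qquad\ell=\sum_j\ell_j .
\]
Average the law of the wall process over the environment. We use Mecke's formula
\cite[Theorem 4.1]{LP}, which expresses a sum over the points of a Poisson process
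as an integral over an added point, and the change of variable
$d\rho=|\dot r_i|dt$. On surviving paths whose hits lie in distinct cells, the
averaged law then has density $e^{\gamma\ell/\vartheta}\varpi_n$ with respect to
$\M$. Here $\varpi_n$ is the probability that the environment causes no further
hit and no killing along the path, given that the $m$ cells of the hits are active
and after the $m$ levels of the hits have been added.

Fix a simple path. Almost surely the values of the strains at its hit times are
all distinct, the velocities $\xi_b$ at its hits have non-zero components, and no
strain is constant on a set of times of positive measure. Let $n\to\infty$. The
hits eventually lie in distinct cells, and the added levels cause no further hits
because the path is simple. In a cell containing a hit, the remaining levels are
avoided with probability at least $e^{-\gamma\ell_j/(\vartheta\kappa)}$, which
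tends to $1$. At most $2Nm$ other cells contain a strain at a hit time, and each of
them is inactive with probability $1-\kappa$. Any other cell causes no hit with
probability at least
\[
1-\kappa+\kappa e^{-\gamma\ell_j/(\vartheta\kappa)}\ge e^{-\gamma\ell_j/\vartheta}.
\]
Consequently $\liminf_ne^{\gamma\ell/\vartheta}\varpi_n\ge(1-\kappa)^{2Nm}$. Take
$\kappa$ small and then $n$ large. By Fatou's lemma, and since the total masses
are at most one, the averaged law is close to $\M$ in total variation.

The same argument applies to two chains which move independently in the same
environment. Indeed the curves $z_b$ of one path form a null set in the plane, so
they almost surely avoid the hit locations of the other. The averaged joint law is
therefore close to $\M\otimes\M$. Thus the value of each observation, and the
probability of survival, have nearly the right mean and a small variance as
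functions of the environment. Chebyshev's inequality gives the result.
\qed

\subsection{Replacement of the walls by wells}

Fix such an environment. We may assume that its levels are distinct, and we number
its types $1,\dots,J$. For $1/\eps\in\mathbb N$ put $w=\eps^3/L$ and
\[
U_j^\eps(r)=\sum_{\rho\in\Pi_j}\one_{[\rho,\rho+\eps]}(r)\,P\Big(\frac{r-\rho}w\Big)
+\sum_lZ_j\Big(\frac{r-l\eps/\vartheta}w\Big).
\]
The second sum is over those $l\in\Z$ for which the summand is supported in the
interior of $Q_j$. Thus each level is replaced by a grating of $\eps^{-2}$ periods,
and the cell is filled with $O(\eps^{-1})$ clusters of length $O(\eps^3)$. The
union of these gratings and of the convex hulls of these clusters is the
{\em carrier} of type $j$. We take
\[
U=V^\circ-V+\sum_{j=1}^JU_j^{\eps_j},
\]
and let first $\eps_J\to0$, then $\eps_{J-1}\to0$, and so on. For small $\eps_j$
the function $U$ is smooth and satisfies the bounds in theorem \ref{sim}.

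For a small $h>0$, let $B_0$ be the set of states in $\cC$ for which every $z_b$ is
at distance at least $2Mh$ from every wall, in the maximum norm.

\begin{lemma}\label{free}
Let $V^*$ be $V^\circ$ plus any fixed collection of the perturbations of types other
than $j$, and let $t\le h$. Then $\Phi_t^{V^*+U_j^\eps}\to\Phi_t^{V^*}$ in measure on
$B_0$ as $\eps\to0$.
\end{lemma}

\proof
The measure of the trajectories which cross a hypersurface is bounded by the
Liouville flux through it. We discard the trajectories on which one of the
following occurs.
\begin{itemize}
\item A strain is in the carrier at time $0$ or $t$. These have measure $O(\eps)$.
\item A bond enters the carrier while a neighbour is in it. On $B_0$ both must be
in gratings or both in clusters, so the measure is
$O(\eps)+O(\eps^{-1}\eps^2)$.
\item A bond enters a cluster with speed less than $\eps$, or a grating with speed
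less than $\eps^{1/4}$. The measure is $O(\eps^{-1}\eps^2)+O(\eps^{1/2})$.
\end{itemize}
Consider a passage of bond $i$ through a component of the carrier, on a remaining
trajectory. During it, $\dot r_i^2+4U_j^\eps(r_i)$ has a bounded derivative with
respect to $r_i$. Its change is thus of the order of the length of the component,
which is much less than the squared entry speed. Since $U_j^\eps\le0$ the bond
passes straight through, in a time $O(\eps^2)$ for a cluster and $O(\eps^{3/4})$ for
a grating. The change in its velocity is of the same order, and hence so is the
impulse $\int(U_j^\eps)'(r_i)\,dt$.

The numbers of passages through clusters and gratings have integrals
$O(\eps^{-1})$ and $O(1)$ over $B_0$. So the total duration of the passages and the
sum of the moduli of their impulses tend to zero in measure. Let $I(t')$ be the
vector of impulses accumulated up to time $t'$. It is bounded, because the momenta
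are, and it is small when no passage is in progress. By Gronwall's inequality the
two trajectories differ at time $t$ by at most $C|I(t)|+C\int_0^t|I|$, and this
tends to zero in measure.
\qed

For a level $\rho\in\Pi_j$ and a pair $b=(i,i')$, let $B(j,\rho,b)$ be the open set
of states in $\cC\setminus B_0$ with the following property. If the strains are
changed by at most $2M\sqrt h$, then $r_i$ stays in $A_1$ and meets no level except
$\rho$, $r_{i'}$ stays in the interior of $Q_j$, and the other strains meet no level
and no closed active cell. These sets are disjoint.

For $\omega\in B=B(j,\rho,b)$, start the wall process at $\omega$. Let
$\mathsf H_B\psi(\omega)$ be the expectation of $\psi(\omega(\sqrt h))$, restricted
to surviving paths which have exactly one hit and along which neither component of
$\xi_b$ vanishes. Put $\mathsf H_B\psi=0$ outside $B$.

\begin{lemma}\label{hit}
For non-negative $\psi_1,\psi_2\in L^2(\R^{2N})$,
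\[
\liminf_{\eps\to0}\int_B\psi_1\,\big(\psi_2\circ\Phi^{V^\circ+U_j^\eps}_{\sqrt h}\big)\,d\omega
\ge\int\psi_1\,\mathsf H_B\psi_2\,d\omega .
\]
\end{lemma}

\proof
By density we may take $\psi_1,\psi_2$ continuous with compact support, and
$\psi_1$ supported in $B$. Write $z_b=(y,x)$. Let $\bar\omega$ consist of the other
strains, the other momenta and the sum of the three momenta; it has a bounded time
derivative. Parametrize the paths on the right by the time $t$ and the state
$(x,\xi,\bar\omega)$ of the hit. With respect to $dt\,dx\,d\xi\,d\bar\omega$, suitably
normalized, the undeflected paths have weight $|\xi_1|(1-q(\xi))$ and the scattered
ones have weight $\vartheta c(\xi)\,d\varphi$. We exhibit two disjoint families of
trajectories which converge to these paths and whose flux measures converge to these
weights. It suffices to do so on compact sets of parameters which exhaust the
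measure.

While $y$ is in the grating and $x$ is outside the clusters, $\mathsf e$ and
$\mathsf m$ have bounded time derivatives. Over a time $O(\eps)$ the label $\xi$
therefore changes by $O(\eps)$, and $x$ advances by $w(\Delta(\xi)+o(1))$ per period.
Across the whole grating it advances by a distance
\begin{equation}\label{sweep}
\eps^{-2}w\big(|\Delta(\xi)|+o(1)\big)=\big(q(\xi)+o(1)\big)\,\eps/\vartheta ,
\end{equation}
and $\eps/\vartheta$ is the spacing of the clusters.

Parametrize the first family at the entrance to the grating, where the flux has
density $|\xi_1|$. By \eqref{sweep}, a fraction $1-q(\xi)+o(1)$ of the values of $x$
between consecutive clusters leads to a passage which stays at a distance much
greater than $w$ from all clusters. These trajectories leave with velocity
$\xi+o(1)$, and they have the required weight.

For the second family fix a cluster and a period of the grating, omitting an
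arbitrarily small fraction of the periods at its ends. Magnify lengths and times by
$1/w$. The equations become \eqref{two}, with $Z=Z_j$, up to forces of size $O(w)$.
Consider the incoming free orbits $(\xi,\varphi)$, $0<\varphi<1$, whose unperturbed
continuation has $x=\varphi\Delta$ at the left end of the chosen period. Start true
trajectories on these orbits, at an end of a period a large fixed number of periods
earlier. They have flux density $wLc(\xi)\,d\varphi$. By continuous dependence they
follow the scattering orbit of \eqref{two} until it is far from the cluster and
drifting away, with label $\xi'+o(1)$. Since $q(\xi),q(\xi')<1$, \eqref{sweep} shows
that they meet no other cluster between entering and leaving the grating. In
particular, different parameters give different trajectories. There are $\eps^{-2}$
periods, and $\vartheta/\eps$ clusters per unit length in $x$. The total weight
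therefore converges to
$\eps^{-3}\vartheta wLc(\xi)\,d\varphi=\vartheta c(\xi)\,d\varphi$.

In both families, before and after the grating only $x$ meets the carrier, and it
does so with speed bounded below. The estimate of passages in the proof of lemma
\ref{free} shows that the end points converge to those of the limiting path. The
only exceptions are the trajectories with $x$ in a cluster at time $0$ or $\sqrt h$,
and these have measure $O(\eps^2)$.
\qed

\noindent{\em Completion of the proof of theorem \ref{sim}.}
Fix $t\le T$. We assign an itinerary to a path, starting at time $0$. If the current
state is in $B_0$, advance by $h$, or up to $t$ if that is nearer. If it is in some
$B(j,\rho,b)$, the type $j$ has not yet been used, and at least $\sqrt h$ remains,
advance by $\sqrt h$. In all other cases discard the path. There are finitely many
itineraries, and they define disjoint events. Writing
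$\mathsf U_s\psi=\psi\circ\Phi_s^{V+U}$, we obtain
\begin{equation}\label{itin}
\langle f,\mathsf U_tg(t,\cdot)\rangle\ge\sum_{\rm itineraries}
\big\langle f,(\one_{B^{1}}\mathsf U_{t_1})\cdots(\one_{B^{m}}\mathsf U_{t_m})\,
g(t,\cdot)\big\rangle .
\end{equation}
All the factors are positive contractions on $L^2$. When the $\eps$'s are small, a
factor belonging to $B(j,\rho,b)$ depends on $\eps_j$ alone, because no other carrier
can be reached.

Let $\eps_J\to0$. By lemma \ref{free} and preservation of measure, the factors
belonging to $B_0$ converge strongly, together with their adjoints, to the same
factors with $U_J$ removed. At most one other factor depends on $\eps_J$, and lemma
\ref{hit} bounds it below by $\mathsf H_B$. Repeat this for
$\eps_{J-1},\dots,\eps_1$. The iterated lower limit of \eqref{itin} is then at least
the expectation of $g(t,\omega(t))$ for the wall process, restricted to paths which
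have an itinerary and whose long steps are as in the definition of $\mathsf H_B$.

Almost every surviving path is of this kind when $h$ is small. Indeed its finitely
many hits are transversal, so it is outside $B_0$ only within a time $O(h)$ of a hit.
A short step cannot contain a hit, and the long step which begins just before a hit
ends in $B_0$. Let $h\to0$ and integrate in $t$, using Fatou's lemma. The iterated
lower limit of the value for $\Phi^{V+U}$ is thus at least the value for the wall
process. The same holds for $1-g$, and the wall process survives with probability
close to one. Choosing $\eps_1,\dots,\eps_J$ successively small proves the theorem.
\qed

\section{Application: the Euler limit of the deterministic chain}\label{appl}

Theorems \ref{noisy} and \ref{sim} together give potentials which are good on an
arbitrarily long range of sizes. The lower end of the range can be fixed before the
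upper end, and this is what allows us to treat all $N$.

\begin{lemma}\label{window}
Each $\cE_N^n$ is upper semicontinuous on $\cV$. For every non-empty open set
$\mathcal O\subset\cV$ and every $n$ there is $N_*$ such that, for every
$N^*\ge N_*$, the open set
\[
\{V\in\mathcal O:\ \cE_N^n(V)<1/n\ \text{ for }N_*\le N\le N^*\}
\]
is non-empty.
\end{lemma}

\proof
The error \eqref{err} is, up to a change of time scale, the value of an observation.
Suppose that $V_m-V$ is uniformly bounded and tends to zero in measure, and let
$\lambda^m\in\cK_n(V_m)$. The functions $\Psi$ converge in $C^\infty_{loc}$, so a
subsequence of $\lambda^m$ converges in $C^1$ to an element of $\cK_n(V)$. The
corresponding observations converge too: the densities $f$ in $L^1$, and the
functions $g$ uniformly. If $V_m\to V$ in $\cV_0$, the flows also converge locally
uniformly. This proves upper semicontinuity on $\cV_0$, in which each $\cV$ is
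continuously embedded.

Let $\cV=\cV_R$. Regular potentials are dense: cut $U$ off and multiply it by a
number near $1$, avoiding a countable set. Take a regular $V\in\mathcal O$. Choose
$A_1,A_2$ so remote and $\eta$ so small that $V+U\in\mathcal O$ whenever
$U\in C_c^\infty(A_1\cup A_2)$ and $|U|\le2\eta$. Lemma \ref{cluster} fixes the
meaning of admissibility. Theorem \ref{noisy}, with $\delta=1/(2n)$, then gives
$\gamma$ and $N_*$.

Now let $N^*$ be given. Apply theorem \ref{sim} with $\delta=1/m$ to the observations
which come from $N_*\le N\le N^*$ and from a finite $1/m$-net of the compact set
$\cK_n(V)\subset C^1$. We obtain potentials $V_m=V+U_m\in\mathcal O$, with $U_m$
bounded and tending to zero in measure. By the convergence of observations noted
above, $\limsup_m\cE_N^n(V_m)\le1/(2n)$ for each of these $N$. This proves the lemma
for $\cV_R$.

For $\cV_{an}$ use convolution with the heat kernel $G_s$. If $U$ is entire and
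tends to zero on $\R$, then $U*G_s$ has bounded derivatives on $\R$ and converges to
$U$ uniformly there as $s\to0$. It also converges locally uniformly on $\mathbb C$. To
see this at a point $z$, replace part of the real axis by two segments of slope at
most $\frac12$ which meet at $z$. So regular potentials are again dense. Next, if
$U\in C_c^\infty$ is supported in $\{|r|>3R'\}$, then $U*G_s$ is entire and bounded on
$\R$ by $\|U\|_\infty$. It tends to $U$ in the topology of $\cV_0$, and to zero
uniformly on $\{|z|\le R'\}$. We may therefore repeat the argument above and, by upper
semicontinuity on $\cV_0$, replace $U_m$ by $U_m*G_s$ at the end.
\qed

\noindent{\em Proof of theorem \ref{main}.}
(ii) Let $\mathcal G_n$ be the set of $V$ for which there is $N_n\ge n$ with
$\cE_N^n(V)<1/n$ for all $N\in[N_n,N_n^2]$. By lemma \ref{window} it is open and
dense. For $V\in\bigcap_n\mathcal G_n$ take
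$\mathcal N=\mathbb N\cap\bigcup_n[N_n,N_n^2]$. A classical solution with rational $T$
lies in $\cK_n(V)$ for all large $n$. The case of general $T$ follows because the
distance is bounded.

(i) We construct a tree of closed balls, starting from any ball as generation $1$. To
a ball $B$ of generation $n$ attach a number $N_*(B)\ge n$ given by lemma
\ref{window} for its interior; this number may be increased at will. Define $2^n$
children $B_l\subset B$, of radius at most $1/n$, one after another. Put
$M_1=N_*(B)$. Given $M_l$, choose $B_l$ so that
\[
\cE_N^n<1/n\ \text{ on }B_l\qquad\text{for }N_*(B)\le N\le M_l .
\]
Then choose $N_*(B_l)>M_l$ and put $M_{l+1}=N_*(B_l)$. The point of this construction
is that the gaps $(M_l,M_{l+1})$, in which we know nothing about $B_l$, are disjoint
for different children.

Descend the tree by choosing a child uniformly at each step. The resulting balls
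$B^{(1)}\supset B^{(2)}\supset\cdots$ intersect in a single random potential $V$. Fix
$n_0$, and let $N$ exceed $N_*(B)$ for the finitely many balls of generation $n_0$.
There is an $n\ge n_0$ with $N_*(B^{(n)})\le N<N_*(B^{(n+1)})$. We then have
$\cE_N^{n_0}(V)\le\cE_N^n(V)<1/n_0$, unless $N$ lies in the gap of the child chosen at
step $n$. For each $n$ this has probability at most $2^{-n}$. Hence
\[
\mathbf P\{\cE_N^{n_0}\ge1/n_0\}\le2^{1-n_0}\qquad\text{for all large }N .
\]
As $\cE_N^n$ increases with $n$, this gives the convergence in (i). Finally, mix the
measures obtained from a countable base of starting balls, with positive weights. The
mixture charges every non-empty open set and has the same property.
\qed

\appendix
\section{Appendix: Commutators along the chain}\label{app}

The following computation holds on the ring and on the infinite chain. A function is
{\em local} if it depends on finitely many variables, and a vector field is local if
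it has finitely many components, each of them local. Write $\dot Y=[\cA,Y]$ and
$V_j''=V''(r_j)$. Direct calculation from \eqref{eom} gives
\begin{equation}\label{jac}
\dot D_j=\partial_{r_{j+1}}-2\partial_{r_j}+\partial_{r_{j-1}},\qquad
\ddot D_j=V''_{j+1}D_{j+1}-2V_j''D_j+V''_{j-1}D_{j-1}.
\end{equation}
The functions $\dot r_j$ satisfy the second of these equations as well. For the pair
$(0,1)$ use as coordinates $K$, $\alpha$, the sum $p_{-1}+p_0+p_1$, the other momenta
and the strains. Let $X=\partial_\alpha$.

\begin{lemma}\label{comm}
Let $\fg$ be a set of smooth local vector fields on an open subset of $\{K>0\}$.
Assume that
\begin{itemize}
\item[(a)] $\fg$ is closed under sums, multiplication by smooth local functions,
commutators, and $Y\mapsto\dot Y$;
\item[(b)] if $Y$ has only momentum components and $V''_jY\in\fg$, then $Y\in\fg$.
\end{itemize}
If $X\in\fg$, then $\fg$ contains $D_j-\dot r_j\partial_K$ and
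$\dot D_j-\ddot r_j\partial_K$ for every $j$.
\end{lemma}

\proof
The derivatives of the strains are affine in the momenta, and $\dot K$ is linear in
$(\dot r_0,\dot r_1)$. Hence
\[
\cA=\cA_0+\mathcal B+mX,\qquad
\mathcal B=\sqrt K\,(\cos\alpha\,\cA_1+\sin\alpha\,\cA_2),
\]
where $m$ is a local function, $\mathcal B$ is local, and the coefficients of
$\cA_0,\cA_1,\cA_2$ do not depend on $K$ or $\alpha$. Modulo multiples of $X$,
\[
[X,[X,\cA]]=-\mathcal B,\qquad[\partial_K,\cA]=\mathcal B/(2K).
\]
So $\mathcal B\in\fg$, and therefore $[\cA,\partial_K]\in\fg$.

Put $Y_j=D_j-\dot r_j\partial_K$. For $j=0,1$ the field $D_j$ preserves the sum of the
three momenta and $D_jK=\dot r_j$. Thus $Y_0$ and $Y_1$ are multiples of $X$. By
\eqref{jac}, and since $[\cA,\partial_K]\in\fg$, we have modulo $\fg$
\[
\dot Y_j=\dot D_j-\ddot r_j\partial_K,\qquad
\ddot Y_j=V''_{j+1}Y_{j+1}-2V_j''Y_j+V''_{j-1}Y_{j-1}.
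\]
By (b) and induction in both directions, every $Y_j$ belongs to $\fg$, and then so
does every $\dot Y_j$.
\qed

\end{document}
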